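\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pd}{\partial}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Harnack inequalities with arbitrary phase]{Harnack inequalities and Liouville theorems for Lagrangian mean curvature type equations with arbitrary phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an interior Harnack inequality for the linearized equations of special Lagrangian graphs and of shrinkers, expanders, translators, and rotators of the Lagrangian mean curvature flow. It holds in all dimensions and for all phases, and its constant does not depend on the Hessian of the potential. It comes from a relative isoperimetric inequality for almost calibrated gradient graphs. We also obtain Liouville theorems for Hamiltonian stationary graphs and ancient flows, and Hessian estimates for a class of nonconvex solitons.
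\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a function on a domain in $\R^n$, $n\ge2$, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $D^2u$. The gradient graph $X=(x,Du(x))\subset\C^n$ is Lagrangian, with induced metric $g=I+(D^2u)^2$ and \textit{Lagrangian angle}
\[
\theta=\sum_{i=1}^n\arctan\lambda_i .
\]
Its mean curvature vector is $H=J\nabla\theta$ \cite{HL}. The graph is \textit{special Lagrangian} if $\theta$ is constant and \textit{Hamiltonian stationary} if $\Delta_g\theta=0$. A family of graphs moves by \textit{Lagrangian mean curvature flow} if
\begin{equation}\label{flow}
u_t=\theta .
\end{equation}
The shrinkers and expanders, the translators, and the rotators of this flow are described, in that order, by
\begin{align}
\theta&=s_1+s_2(x\cdot Du-2u),\label{shr}\\
\theta&=t_1+t_2\cdot x+t_3\cdot Du,\label{tra}\\
\theta&=r_1+\tfrac{r_2}{2}(|x|^2+|Du|^2).\label{rot}
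\end{align}
All of these are \textit{Lagrangian mean curvature type equations}
\begin{equation}\label{lmc}
\theta=\Theta(x,u,Du),\qquad \Theta=\Theta(x,z,p).
\end{equation}
The linearization of \eqref{lmc} at $u$ is
\begin{equation}\label{lin}
\mathcal Lh=g^{ij}h_{ij}-\Theta_p\cdot Dh-\Theta_zh .
\end{equation}

The operator $\mathcal L$ degenerates where the Hessian is large. Bhattacharya--Wall \cite{BW} controlled it for hypercritical phase, $|\Theta|\ge(n-1)\frac\pi2$. There $u$ or $-u$ is convex, and a rotation of $\C^n$ makes $\mathcal L$ uniformly elliptic. For subcritical phase, $|\Theta|<(n-2)\frac\pi2$, there is in general no such rotation, and the gradient does not control the Hessian. We show that $\mathcal L$ nevertheless satisfies a Harnack inequality, whatever the phase.

\medskip
\noindent\textbf{Notations.}
\begin{itemize}
\item[I.] $B_r\subset\R^n$ is the open ball of radius $r$ about the origin, and $f_r$ is the mean of $f$ over $B_r$ with respect to \emph{Lebesgue} measure.
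\item[II.] Functions of $x$ are identified with functions on the graph. We write $dv=V\,dx$, $V=\sqrt{\det g}$, for its area measure and $\nabla$ for its gradient.
\item[III.] $\mathcal K_M=\overline B_2\times[-M,M]\times\overline B_M$, and $\kappa=\frac n{n-1}$.
\end{itemize}
\medskip

We now state the main results.

\begin{theorem}\label{T1}
Let $u\in C^3(B_2)$ solve \eqref{lmc} with $|u|,|Du|\le M$, where $\Theta\in C^1(\mathcal K_M)$ and $|D\Theta|\le\nu$. Then every positive solution $h\in C^2(B_2)$ of $\mathcal Lh=0$ satisfies
\[
\sup_{B_1}h\le C(n,M,\nu)\inf_{B_1}h .
\]
\end{theorem}

This covers \eqref{shr}, \eqref{tra}, \eqref{rot} and the special Lagrangian equation. It is a case of the next theorem, in which $u$ need not solve any equation. We assume only that
\begin{equation}\label{A}
|u|,\,|Du|\le M\quad\text{and}\quad|\theta-\Theta(x,u,Du)|\le\frac\pi2-\delta\qquad\text{in }B_2,
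\end{equation}
where $0<\delta\le\frac\pi2$ and $\Theta$ is continuous on $\mathcal K_M$, with modulus of continuity $\mu$. For constant $\Theta$, this says that the graph is \textit{almost calibrated}.

\begin{theorem}\label{T2}
Let $u\in C^3(B_2)$ satisfy \eqref{A}.
\begin{itemize}
\item[(1)] If $0<r<s<2$ and $f$ is locally Lipschitz in $B_2$, then
\begin{equation}\label{SP}
\int_{B_r}dv\le C,\qquad
\Big(\int_{B_r}|f-f_s|^{\kappa}\,dv\Big)^{1/\kappa}\le C\int_{B_s}|\nabla f|\,dv,
\end{equation}
where $C=C(n,M,\delta,\mu,r,s)$.
\item[(2)] Let $h\in C^2(B_2)$ be positive and satisfy
\begin{equation}\label{super}
\Delta_gh+\langle Z,\nabla h\rangle_g+ch\le0,\qquad\text{where }|Z|_g,\,|c|\le\nu .
\end{equation}
Then, with $C=C(n,M,\delta,\mu,\nu)$,
\begin{equation}\label{weakH}
\inf_{B_1}h\ge C^{-1}\exp\big((\log h)_{7/4}\big).
\end{equation}
If equality holds in \eqref{super}, then $\sup_{B_1}h\le C\inf_{B_1}h$.
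\end{itemize}
\end{theorem}

The second inequality in \eqref{SP} is the functional form of a relative isoperimetric inequality: the graph cannot be cut into two large pieces along a small hypersurface.

\begin{remark}
The estimates \eqref{SP} fail for $\delta=0$. The functions $k^{-1}\sin(kx_1)$ have $|Du|\le1$ and $|\theta|<\frac\pi2$, and their areas are unbounded. The gradient bound cannot be replaced by a bound on $|u|$, even when $\theta=0$. The solutions $\frac12(x_1^2-x_2^2)\cos(2kx_3)-x_1x_2\sin(2kx_3)$ of Fan--Li--Wang \cite{FLW} are uniformly bounded in $B_2$ and have unbounded area.
\end{remark}

Linear growth of the gradient is preserved under blow-down. This leads to Liouville theorems that involve no convexity and no Hessian bound.

\begin{theorem}\label{T3}
Let $u\in C^\infty(\R^n)$ satisfy $|Du(x)|\le K(1+|x|)$.
\begin{itemize}
\item[(1)] If $\osc_{\R^n}\theta<\pi$, then every harmonic function on the graph that is bounded below is constant.
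\item[(2)] Let the graph be Hamiltonian stationary. If $\osc_{\R^n}\theta<\pi$, or if $\int_{B_R}dv=O(R^n)$ as $R\to\infty$, then it is special Lagrangian.
\item[(3)] Let the graph be special Lagrangian. If it lies in a half-space of $\R^{2n}$, then it is invariant under the translations along a line. If $x\cdot Du-2u$ is bounded on one side, then $u$ is a quadratic polynomial.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T4}
Let $u$ be a smooth solution of \eqref{flow} on $\R^n\times(-\infty,0]$ with $|Du(x,t)|\le K(1+|x|+\sqrt{|t|})$. Suppose that $\sup\theta-\inf\theta<2\pi$, or that for some $C_0$
\begin{equation}\label{growth}
\sup_{-R^2\le t\le0}\int_{B_R}dv_t\le C_0R^n\qquad\text{for all }R\ge1 .
\end{equation}
Then $\theta$ is constant, and the flow is a static special Lagrangian graph.
\end{theorem}

By \eqref{weakH}, a Jacobi inequality for $\log V$ implies a Hessian estimate at any phase. The following application includes nonconvex shrinkers, expanders and translators of subcritical phase.

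\begin{corollary}\label{C1}
Let $u\in C^4(B_2)$ solve \eqref{lmc} with $|u|,|Du|\le M$, where $\Theta$ is affine in $p$ and $\|\Theta\|_{C^2(\mathcal K_M)}\le\nu$. If $\lambda_i\lambda_j\ge-\frac32$ for all $i,j$, then $|D^2u|\le C(n,M,\nu)$ in $B_1$.
\end{corollary}

\begin{remark}
These are a priori results for classical solutions. They do not settle the partial regularity of viscosity solutions. The bound $M$ deteriorates under blow-up, so no H\"older estimate for $Du$ follows. We do not know whether the conditions on $\theta$ or on the area in Theorems \ref{T3}(2) and \ref{T4} can be dropped altogether.
\end{remark}

For the special Lagrangian equation with $|\Theta|\ge(n-2)\frac\pi2$, Hessian estimates are known, see Wang--Yuan \cite{WaY} and the references there. They make $\mathcal L$ uniformly elliptic. Below this threshold there are the singular solutions of Nadirashvili--Vl\u adu\c t \cite{NV}, Wang--Yuan \cite{WdY} and Mooney--Savin \cite{MoS}, and the graphical cone of Bhattacharya--Orriols--Skorobogatova \cite{BOS}. In particular, \cite{WdY} contains smooth solutions with bounded gradient and unbounded Hessian.

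The model for Theorem \ref{T2} is the work of Bombieri--Giusti \cite{BG} on area-minimizing hypersurfaces. Their argument uses codimension one, and its conclusion is false for general special Lagrangian submanifolds, as small Lawlor necks show. Theorem \ref{T1} is also an analogue of the Harnack inequality of Caffarelli--Guti\'errez \cite{CG} for the linearized Monge--Amp\`ere equation. The closest results for Lagrangian graphs are the relative isoperimetric inequalities of Chen--Warren--Yuan \cite{CWY} and Bhattacharya--Wall \cite{BW} for convex potentials, and Ding's Poincar\'e and mean value inequalities \cite{Ding}. Ding's constants depend on $\sup V$ or, after a rotation, on a lower bound for $D^2u$.

Warren \cite{War} proved the Liouville property for graphs of semiconvex potentials and applied it to the Hamiltonian stationary equation. Liouville theorems for \eqref{flow} were proved under Hessian conditions by Nguyen--Yuan \cite{NY}, and under convexity and a growth restriction by Bhattacharya--Warren--Weser \cite{BWW}. Conditions like the one in Corollary \ref{C1} go back to Tsui--Wang \cite{TW}. They were used for Hessian estimates with constant phase in \cite{WY,Ding}.

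Our proof starts from Fu's theorem \cite{Fu} that a vertically bounded Lagrangian cycle is determined by its potential. We prove a quantitative version with a weight. Its proof uses the operator $d\Lambda d$, a relative of Rumin's differential \cite{Rum}. Combined with the calibration, it shows that a piece of the graph with large area and small boundary must have a large projection to $\R^n$. The isoperimetric inequality of $\R^n$ can then be lifted to the graph. The Harnack inequality follows by the methods of Moser \cite{Mos} and Bombieri--Giusti \cite{BG}. For the flow, $\theta$ is the momentum dual to $t$. This allows test forms that are linear in $\theta$, and doubles the admissible range of the angle.

\section{Preliminaries}

We have $|\nabla f|^2=g^{ij}f_if_j$ and $|H|=|\nabla\theta|$. The eigenvalues of $g$ lie between $1$ and $V^2$, so
\begin{equation}\label{grad}
|\nabla f|\le|Df|\le V|\nabla f| .
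\end{equation}
With the Euclidean Poincar\'e inequality, this gives
\begin{equation}\label{EP}
\int_{B_s}|f-f_s|\,dx\le C(n)\,s\int_{B_s}|\nabla f|\,dv .
\end{equation}
We use coordinates $(x,p)$ on $\C^n$. The form $\Omega=(dx_1+i\,dp_1)\wedge\dots\wedge(dx_n+i\,dp_n)$ satisfies
\begin{equation}\label{cal}
X^*\Omega=\det(I+iD^2u)\,dx=e^{i\theta}dv .
\end{equation}
The Laplace--Beltrami operator is $\Delta_g=g^{ij}\pd_{ij}-g^{jk}u_{kl}\theta_l\,\pd_j$, see \cite[Section 2]{BW}. If $u$ solves \eqref{lmc}, then $D\theta=\Theta_x+\Theta_zDu+D^2u\,\Theta_p$. Hence
\begin{equation}\label{drift}
g^{ij}\pd_{ij}-\Theta_p\cdot D=\Delta_g+\langle Z,\nabla\,\cdot\,\rangle_g,\qquad
Z=g^{-1}\big(D^2u\,(\Theta_x+\Theta_zDu)-\Theta_p\big).
\end{equation}
The matrices $g^{-1/2}$ and $g^{-1/2}D^2u$ have operator norm at most one. Therefore $|Z|_g\le|\Theta_x|+|\Theta_z||Du|+|\Theta_p|$.

Along \eqref{flow}, the heat operator of the moving graph is $\Box=\pd_t-g^{ij}\pd_{ij}$, and $\Box\theta=0$. Given $X_0\in\C^n$ and $t<t_0$, put
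\[
\rho=(4\pi(t_0-t))^{-n/2}\exp\big(-|X-X_0|^2/4(t_0-t)\big).
\]
If $w\ge0$ is $C^2$ and compactly supported in $x$, the evolution of area and Huisken's monotonicity formula (see \cite{Eck}) give
\begin{equation}\label{mono}
\frac d{dt}\int w\,dv=\int(\Box w-|H|^2w)\,dv,\qquad
\frac d{dt}\int w\rho\,dv\le\int(\Box w)\rho\,dv .
\end{equation}

We will use the following standard fact \cite[Lemma 6.1]{Giu} several times.

\begin{lemma}\label{iter}
Let $F\ge0$ be bounded on $[r,s]$, and let $0<\gamma<1$. If $F(r')\le\gamma F(s')+A(s'-r')^{-N}$ whenever $r\le r'<s'\le s$, then $F(r)\le C(\gamma,N)A(s-r)^{-N}$.
\end{lemma}

\section{A weighted estimate for Hessian minors}

In this section $u$ is a $C^3$ function of $m$ variables and $X=(x,Du)$. We will need $m=n$ and $m=n+1$. On $\R^{2m}$, set
\[
\sigma=\sum dx_i\wedge dp_i,\quad\alpha=\sum p_i\,dx_i,\quad Y=\sum p_i\pd_{p_i},\quad
\Lambda\eta=\sum\eta(\pd_{p_i},\pd_{x_i},\,\cdot\,).
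\]
Note that $X^*\alpha=du$. A form has \textit{weight} $k$ if it is a sum of terms
\[
a(x)\,p^\beta\,dx_I\wedge dp_J,\qquad|\beta|+|J|=k,
\]
with smooth complex coefficients $a$. We write $\|\omega\|_j$ for the largest $C^j$ norm of a coefficient of $\omega$.

The operators $d$ and $\iota_Y$ preserve the weight, and $\Lambda$ lowers it by one. So $\mathcal D=d\Lambda d$ takes $m$-forms of weight $k$ to $m$-forms of weight $k-1$. It does not enlarge the supports of the coefficients, and $\|\mathcal D\omega\|_j\le C\|\omega\|_{j+2}$.

\begin{lemma}\label{ident}
If $\omega$ is an $m$-form of weight $k$, then
\begin{equation}\label{id}
k\,X^*\omega=d\big(X^*\iota_Y\omega+u\,X^*\Lambda d\omega\big)-u\,X^*\mathcal D\omega .
\end{equation}
\end{lemma}

\begin{proof}
We claim that $\iota_Y\eta=\alpha\wedge\Lambda\eta$ on every Lagrangian plane, for every $(m+1)$-form $\eta$. Extend a basis $e_1,\dots,e_m$ of the plane to a symplectic basis $e_i,e_i'$ with $\sigma(e_i,e_j')=\delta_{ij}$. Since $\Lambda$ is contraction with the Poisson bivector, $\Lambda\eta=\sum\eta(e_i',e_i,\cdot)$. The $e_j'$ component of $Y$ is $\sigma(e_j,Y)=\alpha(e_j)$. Hence
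\begin{align*}
(\alpha\wedge\Lambda\eta)(e_1,\dots,e_m)
&=\sum_j(-1)^{j-1}\alpha(e_j)\,\eta(e_j',e_j,e_1,\dots,\widehat{e_j},\dots,e_m)\\
&=\sum_j\alpha(e_j)\,\eta(e_j',e_1,\dots,e_m)=\eta(Y,e_1,\dots,e_m),
\end{align*}
as claimed.

The Lie derivative of $\omega$ along $Y$ is $k\omega$, so $k\omega=d\iota_Y\omega+\iota_Yd\omega$. By the claim,
\[
X^*\iota_Yd\omega=du\wedge X^*\Lambda d\omega=d(u\,X^*\Lambda d\omega)-u\,X^*\mathcal D\omega .\qedhere
\]
\end{proof}

\begin{proposition}\label{minors}
Let $|u|,|Du|\le M$ in $B_2\subset\R^m$, and let $f$ be a complex-valued Lipschitz function on $B_s$, $s<2$. Let $\omega$ be an $m$-form of weight $k$ whose coefficients are compactly supported in $B_s$, with $\|\omega\|_{2k}\le A$ for some $A\ge1$. Then for $0<\varepsilon\le1$,
\[
\Big|\int f\,X^*\omega\Big|\le\varepsilon\int_{B_s}|f|\,dv+C\Big(\frac A\varepsilon\Big)^{N}\Big(\int_{B_s}|f|\,dx+\int_{B_s}|\nabla f|\,dv\Big),
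\]
where $C$ and $N$ depend only on $m,k,M$.
\end{proposition}

\begin{proof}
We use induction on $k$. If $k=0$, then $\omega=a(x)\,dx$ and the claim is clear.

Let $k\ge1$. Extend $u$ to an $M$-Lipschitz function on $\R^m$ that is bounded by $M$. Let $u_\ell$ be its mollification at scale $\ell\in(0,1]$. Then $|u-u_\ell|\le M\ell$ and $\|u_\ell\|_{C^j}\le C_jM\ell^{-j}$. Multiplying \eqref{id} by $f$ and integrating by parts, we get
\begin{equation}\label{split}
\begin{aligned}
k\int f\,X^*\omega={}&-\int df\wedge\big(X^*\iota_Y\omega+u\,X^*\Lambda d\omega\big)\\
&-\int f\,(u-u_\ell)\,X^*\mathcal D\omega-\int f\,X^*(u_\ell\,\mathcal D\omega).
\end{aligned}
\end{equation}
Restriction to the graph does not increase the norm of a form, and $|p|\le M$ there. So the first term is at most $CA\int_{B_s}|\nabla f|\,dv$. The second is at most $C_1A\ell\int_{B_s}|f|\,dv$, where $C_1\ge1$. Choose $\ell=\varepsilon/(2C_1A)$. The form $u_\ell\mathcal D\omega$ has weight $k-1$, and
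\[
\|u_\ell\mathcal D\omega\|_{2k-2}\le CA\ell^{-(2k-2)}\le C(A/\varepsilon)^{2k-1}.
\]
The induction hypothesis, with $\varepsilon/2$ in place of $\varepsilon$, now bounds the third term.
\end{proof}

\section{Area bounds and Sobolev inequalities}

We first compare the area measure with Lebesgue measure.

\begin{proposition}\label{compare}
Let $u\in C^3(B_2)$ with $|u|,|Du|\le M$. Let $0<r<s<2$, and let $f\ge0$ be Lipschitz on $B_s$.
\begin{itemize}
\item[(1)] If \eqref{A} holds, then with $C=C(n,M,\delta,\mu,r,s)$,
\begin{equation}\label{cmp1}
\int_{B_r}f\,dv\le C\Big(\int_{B_s}f\,dx+\int_{B_s}|\nabla f|\,dv\Big).
\end{equation}
\item[(2)] With no condition on $\theta$, and with $C=C(n,M,r,s)$,
\begin{equation}\label{cmp2}
\int_{B_r}f\,dv\le C\Big(\int_{B_s}f\,dx+\int_{B_s}(|\nabla f|+f|H|)\,dv\Big).
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
(1) The function $\tilde\Theta(x,p)=\Theta(x,u(x),p)$ on $\overline B_2\times\overline B_M$ has a modulus of continuity that depends only on $\mu$ and $M$. By the Arzel\`a--Ascoli and Weierstrass theorems, there is a complex polynomial $P(x,p)$ with $|P-e^{-i\tilde\Theta}|\le\frac12\sin\delta$ on this set. Its degree and coefficients are bounded in terms of $n,M,\delta,\mu$. By \eqref{A} and \eqref{cal},
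\[
\Re X^*(P\Omega)\ge\tfrac12\sin\delta\;dv .
\]
Let $r\le r'<s'\le s$. Take $0\le\varphi\in C_c^\infty(B_{s'})$ with $\varphi=1$ on $B_{r'}$ and $\|\varphi\|_{C^j}\le C_j(s'-r')^{-j}$. The form $\varphi P\Omega$ is a sum of forms of weights $0,\dots,n+\deg P$. Apply Proposition \ref{minors} to each of them, with a fixed small $\varepsilon$. For $F(r)=\int_{B_r}f\,dv$ we obtain
\[
F(r')\le\tfrac12F(s')+C(s'-r')^{-N}\Big(\int_{B_s}f\,dx+\int_{B_s}|\nabla f|\,dv\Big).
\]
Lemma \ref{iter} gives \eqref{cmp1}.

(2) Repeat the argument with the form $\varphi\Omega$ and the function $fe^{-i\theta}$. Here $fe^{-i\theta}X^*\Omega=f\,dv$ and $|\nabla(fe^{-i\theta})|\le|\nabla f|+f|H|$.
\end{proof}

Take $f=|\theta-\theta_{3/2}|\le n\pi$ in \eqref{cmp2} and use \eqref{EP}. It follows that \emph{every} gradient graph over $B_2$ with $|Du|\le M$ satisfies
\begin{equation}\label{angle}
\int_{B_1}|\theta-\theta_{3/2}|\,dv\le C(n,M)\int_{B_{3/2}}|H|\,dv .
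\end{equation}

The next proposition localizes the isoperimetric inequality for almost calibrated Lagrangians used by Neves \cite{Nev}. It requires no bound on $H$.

\begin{proposition}\label{sobolev}
If \eqref{A} holds, then every Lipschitz function $f$ with compact support in $B_2$ satisfies
\begin{equation}\label{sob}
\Big(\int|f|^\kappa dv\Big)^{1/\kappa}\le C(n,M,\delta,\mu)\int(|\nabla f|+|f|)\,dv .
\end{equation}
\end{proposition}

\begin{proof}
For $a\in\R$, put $U_a=\{x\in B_2:|\theta-a|<\frac\pi2-\frac\delta2\}$. Let $E$ be the part of the graph over a smooth compact domain in $U_a$. By the Federer--Fleming isoperimetric theorem \cite{FF}, $\pd E$ bounds a compactly supported integral current $S$ in $\R^{2n}$ of mass at most $C(n)|\pd E|^\kappa$. The form $\Omega$ is exact, so
\[
\sin(\delta/2)\,|E|\le\Re\int_Ee^{-ia}\Omega=\Re S(e^{-ia}\Omega)\le C(n)|\pd E|^\kappa .
\]
By the coarea formula and approximation, $\|f\|_{L^\kappa(dv)}\le C\int|\nabla f|\,dv$ when $f$ is compactly supported in some $U_a$.

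Now choose a smooth partition of unity $\{\psi_j(x,p)\}$ on $\overline B_2\times\overline B_M$ such that $\tilde\Theta$ oscillates by at most $\delta/4$ on each support. The number of the $\psi_j$ and their gradients are bounded in terms of $n,M,\delta,\mu$. Each function $\psi_j(X)f$ is compactly supported in some $U_a$. Summing over $j$ gives \eqref{sob}.
\end{proof}

For the flow we work on the cylinders $Q_r=B_r\times(-r,r)$.

\begin{proposition}\label{flowarea}
Let $u$ be a smooth solution of \eqref{flow} in $Q_2$ with $|Du|\le M$ and $|\theta-a|\le\pi-\delta$, where $\delta>0$ and $|a|\le\frac{n\pi}2$. Then
\[
\iint_{Q_1}dv\,dt\le C(n,M,\delta).
\]
\end{proposition}

\begin{proof}
\textit{Step 1.} We may assume $u(0,0)=0$. Then $u$ is bounded and Lipschitz in $(x,t)$, with constants depending on $n$ and $M$. Consider the space-time gradient graph $\hat X=(x,t,Du,u_t)$ in $\R^{2n+2}$, with coordinates $(x,t,p,\tau)$. On it, $\tau=\theta$. We orient it by $dt\wedge dx$ and use the notation of Section 3 with $m=n+1$.

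Let $\mathcal F$ be the class of forms
\[
\omega=\omega_0+\tau\,dt\wedge\omega_1+d\tau\wedge dt\wedge\omega_2,
\]
where $\omega_0,\omega_1,\omega_2$ are polynomial in $p$ and contain neither $\tau$ nor $d\tau$. This class is preserved by $d$, by $\Lambda$, and by multiplication with smooth functions of $(x,t)$.

We claim that every $(n+1)$-form $\omega\in\mathcal F$ of weight $k$ satisfies
\begin{equation}\label{dom}
|\hat X^*\omega|\le C(n,k,M)\|\omega\|_0\,(1+|H|)\,dv\,dt .
\end{equation}
Let $e_1,\dots,e_n$ be an orthonormal frame of a time slice of the flow. The tangent space of $\hat X$ has a basis $W,\hat e_1,\dots,\hat e_n$, on which $dv\,dt$ takes the value one, of the following form. The vector $\hat e_i$ projects to $e_i$ in $\C^n$, with $dt(\hat e_i)=0$ and $d\tau(\hat e_i)=\langle\nabla\theta,e_i\rangle$. The vector $W$ projects to $H$, with $dt(W)=1$. The only component not bounded by $1+|H|$ is $d\tau(W)$. It does not appear when we evaluate $\omega$, because $d\tau$ occurs in $\omega$ only together with $dt$. This proves \eqref{dom}.

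\textit{Step 2.} Run the induction of Proposition \ref{minors} within $\mathcal F$, with $f=1$. The first term on the right of \eqref{split} vanishes, and the second is estimated by \eqref{dom}. Thus, if $\omega\in\mathcal F$ has weight $k$, is compactly supported in $Q_r$ with $r<2$, and $\|\omega\|_{2k}\le A$ with $A\ge1$, then
\begin{equation}\label{stminors}
\Big|\int\hat X^*\omega\Big|\le\varepsilon\iint_{Q_r}(1+|H|)\,dv\,dt+C(A/\varepsilon)^N .
\end{equation}

\textit{Step 3.} Choose $\gamma=\gamma(\delta)>0$ so small that
\[
\gamma\cos y+y\sin y\ge\gamma/2\qquad\text{for }|y|\le\pi-\delta .
\]
Put $F(r)=\iint_{Q_r}dv\,dt$. Let $1\le r<s\le\frac32$ and $r'=\frac{r+s}2$. Take $0\le\varphi\in C_c^\infty(Q_{r'})$ with $\varphi=1$ on $Q_r$ and $\|\varphi\|_{C^j}\le C_j(s-r)^{-j}$. The form
\[
\omega=\varphi\,dt\wedge\Re\big[(\gamma-i(\tau-a))e^{-ia}\Omega\big]
\]
is a sum of forms in $\mathcal F$ of weight at most $n+1$. By \eqref{cal},
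\[
\hat X^*\omega=\varphi\big[\gamma\cos(\theta-a)+(\theta-a)\sin(\theta-a)\big]dv\,dt\ge\tfrac\gamma2\varphi\,dv\,dt .
\]
Integrate the first formula of \eqref{mono} in time, with a cutoff $w$ supported in $Q_s$ and equal to one on $Q_{r'}$. This gives $\iint_{Q_{r'}}|H|^2dv\,dt\le C(s-r)^{-2}F(s)$. Hence \eqref{stminors} and the Cauchy--Schwarz inequality yield
\[
F(r)\le C\varepsilon(s-r)^{-1}F(s)+C\big(\varepsilon(s-r)\big)^{-N}.
\]
Take $\varepsilon$ to be a small multiple of $s-r$ and apply Lemma \ref{iter}.
\end{proof}

\section{Proof of the main Theorems}

We use the following form of a lemma of Bombieri--Giusti \cite{BG}. Set $\mathcal Q=\{\kappa^{-i-1/2}:i=0,1,2,\dots\}$.

\begin{lemma}\label{BGlem}
Let $w$ be continuous on $\overline B_{3/2}$, and let $A\ge1$. Suppose that $\int_{B_{3/2}}(1+w^+)\,dv\le A$ and that
\[
\sup_{B_r}e^{qw}\le A(s-r)^{-2n}\int_{B_s}e^{qw}dv\qquad\text{for all }q\in\mathcal Q,\ \ 1\le r<s\le\tfrac32 .
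\]
Then $\sup_{B_1}w\le C(n,A)$.
\end{lemma}

\begin{proof}
Let $F(r)=\sup_{B_r}w^+$. Fix $r<s$ and put $y=F(s)$. If $y\ge y_0(n)$ is large, then, since $\kappa\le2$, there is $q\in\mathcal Q$ with $y^{-1}\log y\le q\le2y^{-1}\log y$. In particular $e^{qy/2}\le y$. Splitting $B_s$ according to whether $w\le y/2$, we find
\[
\int_{B_s}e^{qw}dv\le Ae^{qy/2}+\frac{2A}ye^{qy}\le3Ae^{qy/2}.
\]
Therefore
\[
F(r)\le\frac y2+\frac y{\log y}\log\big(3A^2(s-r)^{-2n}\big).
\]
The right side is at most $\frac34y$ unless $y\le(3A^2)^4(s-r)^{-8n}$. So in all cases $F(r)\le\frac34F(s)+C(s-r)^{-8n}$, and Lemma \ref{iter} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\textit{Step 1.} The area bound is \eqref{cmp1} with $f=1$. Let $r<r'<s$. By \eqref{cmp1} for $|f-f_s|$ and by \eqref{EP},
\[
\int_{B_{r'}}|f-f_s|\,dv\le C\int_{B_s}|\nabla f|\,dv .
\]
Apply \eqref{sob} to $\chi(f-f_s)$, where $\chi$ is a cutoff between $B_r$ and $B_{r'}$. This proves (1).

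\textit{Step 2.} Let $h$ be as in (2). Multiply $h$ by a constant so that $w=\log h$ has $w_{7/4}=0$. Let $\chi\ge0$ be a cutoff function in $B_2$. Testing \eqref{super} with $\chi^2h^{q-1}$ gives
\[
|q-1|\int\chi^2h^q|\nabla w|^2dv\le\int(2|\nabla\chi|+\nu\chi)\chi h^q|\nabla w|\,dv+\nu\int\chi^2h^qdv .
\]
This holds for $q<1$, and for all real $q$ if equality holds in \eqref{super}. If moreover $|q-1|\ge1-\kappa^{-1/2}$, Young's inequality gives
\begin{equation}\label{cacc}
\int\chi^2h^q|\nabla w|^2dv\le\frac C{1+|q|}\int(\chi^2+|\nabla\chi|^2)h^qdv .
\end{equation}
The case $q=0$, with \eqref{grad} and the area bound, shows that $\int_{B_{7/4}}|\nabla w|\,dv\le C$. So by (1),
\begin{equation}\label{logL1}
\int_{B_{3/2}}(1+|w|)\,dv\le C .
\end{equation}

\textit{Step 3.} Apply \eqref{sob} to $\chi^2h^q$ and use \eqref{cacc}. For $1\le r<s\le\frac32$ we get
\begin{equation}\label{RH}
\Big(\int_{B_r}h^{q\kappa}dv\Big)^{1/\kappa}\le\frac{C(1+|q|)}{(s-r)^2}\int_{B_s}h^qdv .
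\end{equation}
If $\pm q\in\mathcal Q$, then $|q|\le1$ and $|q\kappa^j-1|\ge1-\kappa^{-1/2}$ for all $j\ge0$. We iterate \eqref{RH} with exponents $q\kappa^j$ and radii $r+2^{-j}(s-r)$. Since $\sum_j\kappa^{-j}=n$, the result is
\begin{equation}\label{moser}
\sup_{B_r}h^q\le C(s-r)^{-2n}\int_{B_s}h^qdv,
\end{equation}
with $C$ independent of $q$. This holds for $-q\in\mathcal Q$, and also for $q\in\mathcal Q$ when equality holds in \eqref{super}.

By \eqref{logL1} and \eqref{moser}, Lemma \ref{BGlem} applies to $-w$. This gives \eqref{weakH}. In the case of equality it applies to $w$ as well, so $|w|\le C$ in $B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Condition \eqref{A} holds with $\delta=\frac\pi2$ and $\mu(t)=\nu t$. By \eqref{drift}, the equation $\mathcal Lh=0$ is the case of equality in \eqref{super}, with $c=-\Theta_z$ and $|Z|_g\le\nu(2+M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
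For $R\ge1$, the function $R^{-2}(u(Rx)-u(0))$ and its gradient are bounded by $6K$ in $B_2$. Its angle is $\theta(Rx)$.

(1) The rescaled functions satisfy \eqref{A} with a constant $\Theta$ and a fixed $\delta$. If $h$ is harmonic and $\inf h=0$, Theorem \ref{T2} applied to $h+\varepsilon$ gives $\sup_{B_R}h\le C\inf_{B_R}h$ for all $R\ge1$. Letting $R\to\infty$, we get $h=0$.

(2) If $\osc\theta<\pi$, apply (1) to $\theta$. Now assume the area growth condition, and suppose that $\theta$ is not constant. Let $h$ be either $\sup\theta-\theta$ or $\theta-\inf\theta$. Then $h$ is harmonic, and $0<h\le n\pi$ by the strong maximum principle.

We work on the rescaled graph, whose area over $B_2$ is bounded independently of $R$. Put $w=\log h$, so that $|H|=h|\nabla w|\le n\pi|\nabla w|$. The estimate \eqref{cacc} did not use \eqref{A}. With $q=0$ and \eqref{EP}, it gives
\begin{equation}\label{hs1}
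\int_{B_{7/4}}|\nabla w|\,dv+\int_{B_{7/4}}|w-w_{7/4}|\,dx\le C .
\end{equation}
Let $f=(w_{7/4}-w)^+$. Where $f>0$ we have $h\le n\pi e^{-f}$, so $f|H|\le n\pi|\nabla w|$. Hence \eqref{cmp2} and \eqref{hs1} give $\int_{B_{3/2}}f\,dv\le C$.

In place of \eqref{sob}, we use the Michael--Simon inequality \cite{MS},
\[
\|\phi\|_{L^\kappa(dv)}\le C(n)\int(|\nabla\phi|+|\phi||H|)\,dv,
\]
for $\phi=\chi^2h^q$ with $q<0$. The additional term is at most $n\pi\int\chi^2h^q|\nabla w|\,dv$, which \eqref{cacc} controls. So \eqref{RH} holds for $q<0$, and \eqref{moser} holds for $-q\in\mathcal Q$. Lemma \ref{BGlem}, applied to $w_{7/4}-w$, gives $w_{7/4}\le\inf_{B_1}w+C$.

By \eqref{hs1} and Chebyshev's inequality, $h\le C\inf_{B_1}h$ on more than half of $B_{7/4}$, in Lebesgue measure. So at some point this inequality holds for both choices of $h$. Adding the two and scaling back,
\[
\osc_{\R^n}\theta\le C\Big(\inf_{B_R}(\sup\theta-\theta)+\inf_{B_R}(\theta-\inf\theta)\Big).
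\]
The right side tends to zero as $R\to\infty$, which is a contradiction.

(3) Here $\Delta_g=g^{ij}\pd_{ij}$ and $g^{ij}u_{ijk}=0$. So $x_i$, $u_i$ and $x\cdot Du-2u$ are harmonic. Suppose $a\cdot x+b\cdot Du$ is bounded below, with $(a,b)\ne0$. By (1) it is constant. Then $b\ne0$ and $D^2u\,b=-a$, so the graph is invariant under translation by multiples of $(b,-a)$. If $x\cdot Du-2u$ is bounded on one side, it is constant by (1). Then $u-u(0)$ is smooth and homogeneous of degree two, and hence quadratic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
\textit{Step 1.} We show that $\sup\theta-\inf\theta<2\pi$ implies \eqref{growth}. Let $R\ge1$ and $R'=5\sqrt nR$. Cover $B_{R'}$ by $C(n)$ balls of radius $R$ with centers $x_i\in B_{R'}$. Apply Proposition \ref{flowarea} to each function $R^{-2}u(x_i+Rx,R^2(t-3))$. We find a time $t_1\in(-4R^2,-2R^2)$ with $\int_{B_{R'}}dv_{t_1}\le CR^n$.

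The function
\[
w=\big(1-(|x|^2+2n(t-t_1))/R'^2\big)_+^3
\]
satisfies $\Box w\le0$, because $g^{ij}\delta_{ij}\le n$. By \eqref{mono}, $\int w\,dv$ is nonincreasing for $t\ge t_1$. Since $w\ge(16/25)^3$ on $B_R\times[-R^2,0]$, we obtain \eqref{growth}.

\textit{Step 2.} We use the monotonicity formula for $\theta^2$, as in \cite{Nev}. Fix $(x_0,t_0)$ with $t_0\le0$, and center $\rho$ at $X_0=X(x_0,t_0)$ and $t_0$. By \eqref{growth}, $\int\rho\,dv_t$ is bounded for $t\le t_0-\varepsilon$, for each $\varepsilon>0$. Let $\chi(x)$ be a cutoff between $B_R$ and $B_{2R}$. For $|a|\le\frac{n\pi}2$,
\[
\Box\big(\chi^2(\theta-a)^2\big)\le-\chi^2|\nabla\theta|^2+CR^{-2}.
\]
Integrate the second formula of \eqref{mono} from $t$ to $t_2<t_0$. Let $R\to\infty$ and then $t_2\uparrow t_0$. This gives
\begin{equation}\label{hui}
(\theta(x_0,t_0)-a)^2+\int_t^{t_0}\!\!\int|\nabla\theta|^2\rho\,dv\,dt'\le\int(\theta-a)^2\rho\,dv_t .
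\end{equation}

\textit{Step 3.} Take $(x_0,t_0)=(0,0)$ in \eqref{hui}. The right side stays bounded as $t\to-\infty$. So there are times $t_j=-R_j^2\to-\infty$ with $R_j^2\int|\nabla\theta|^2\rho\,dv_{t_j}\to0$.

Fix $\ell\ge1$. The growth of $Du$ gives $\rho\ge c(\ell)R_j^{-n}$ on $B_{2\ell R_j}$ at time $t_j$. Therefore
\[
R_j^{2-n}\int_{B_{2\ell R_j}}|H|^2dv_{t_j}\to0 .
\]
Apply \eqref{angle} to the slice at time $t_j$, rescaled by $\ell R_j$. By \eqref{growth} and the Cauchy--Schwarz inequality, there are constants $a_j$, with $|a_j|\le\frac{n\pi}2$, such that
\[
R_j^{-n}\int_{B_{\ell R_j}}|\theta-a_j|\,dv_{t_j}\to0 .
\]

Now let $(x_0,t_0)$ be arbitrary. For large $j$, its kernel at time $t_j$ is at most $C(n)R_j^{-n}e^{-|x|^2/8R_j^2}$. We use \eqref{hui} with $t=t_j$ and $a=a_j$, and estimate the part outside $B_{\ell R_j}$ by \eqref{growth}. Then
\[
\limsup_{j\to\infty}\,(\theta(x_0,t_0)-a_j)^2\le Ce^{-\ell^2/16},
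\]
where $C$ depends neither on $\ell$ nor on $(x_0,t_0)$. The $a_j$ do not depend on $(x_0,t_0)$ either. So any two values of $\theta$ differ by at most $Ce^{-\ell^2/32}$. Letting $\ell\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
We first derive a Jacobi inequality for $b=\log V$, following the computation in \cite[Section 3]{BW}. At a given point, diagonalize $D^2u$ and put $h_{ijk}=\sqrt{g^{ii}g^{jj}g^{kk}}\,u_{ijk}$. Differentiating $b+i\theta=\log\det(I+iD^2u)$, we have $b_k=\sum_ig^{ii}\lambda_iu_{iik}$ and
\begin{align*}
b_{kk}&=\sum_ig^{ii}\lambda_iu_{iikk}+\sum_{i,j}(1-\lambda_i\lambda_j)g^{ii}g^{jj}u_{ijk}^2,\\
\theta_{ii}&=\sum_kg^{kk}u_{iikk}-\sum_{j,k}(\lambda_j+\lambda_k)g^{jj}g^{kk}u_{ijk}^2 .
\end{align*}
Eliminating the fourth derivatives gives
\[
\sum_kg^{kk}b_{kk}=G+\sum_ig^{ii}\lambda_i\theta_{ii},\qquad G=\sum_{i,j,k}(1+\lambda_i\lambda_k)h_{ijk}^2 .
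\]
Grouping equal terms,
\begin{align*}
G={}&\sum_i(1+\lambda_i^2)h_{iii}^2+\sum_{i\ne j}(3+\lambda_j^2+2\lambda_i\lambda_j)h_{jji}^2\\
&+2\sum_{i<j<k}(3+\lambda_i\lambda_j+\lambda_j\lambda_k+\lambda_k\lambda_i)h_{ijk}^2 .
\end{align*}
At most two of the three products in the last bracket are negative. So $\lambda_i\lambda_j\ge-\frac32$ implies $G\ge\sum_{i,j}\lambda_j^2h_{jji}^2\ge\frac1n|\nabla b|^2$.

Since $\Theta_{pp}=0$, we have $\theta_{ii}=\sum_k\Theta_{p_k}u_{iik}+O(1+|\lambda_i|)$. Hence $\sum_ig^{ii}\lambda_i\theta_{ii}=\Theta_p\cdot Db+O(1)$. With \eqref{drift} and Young's inequality, this yields
\[
\Delta_gb\ge\frac1{2n}|\nabla b|^2-C(n,M,\nu).
\]
Thus $h=e^{-b/2n}$ satisfies $\Delta_gh\le Ch$. By \eqref{weakH}, the inequality $b\le V$, and the area bound in \eqref{SP},
\[
\sup_{B_1}b\le C+b_{7/4}\le C+C\int_{B_{7/4}}dv\le C(n,M,\nu).
\]
Since $|\lambda_i|\le V=e^b$, the estimate follows.
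\end{proof}

\end{document}
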